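# Plane Waves and Dimension-Free Inequalities for Dirichlet and Neumann Eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from gradient estimates for the heat semigroup, we construct approximate plane waves of every frequency on a compact manifold with non-negative Bakry–Émery curvature and convex or empty boundary. It follows that the eigenvalues satisfy
$$\sqrt{\lambda_{k+l}}\le \sqrt{\lambda_k}+C\sqrt{\lambda_l},\qquad k\ge 0,\ l\ge 1,$$
where $C$ is a numerical constant. This holds for the closed and Neumann problems, and for the Dirichlet problem on an arbitrary subdomain. In particular $\lambda_{k+1}-\lambda_k\le C\sqrt{\lambda_1\lambda_k}$ for $k\ge1$, which answers a question of Funano and Shioya in a stronger form. We also obtain $\lambda_k\le C(k/l)^2\lambda_l$ for $k\ge l\ge1$. All three bounds are optimal up to the value of $C$.

## 1 Introduction

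Let $M$ be a compact connected Riemannian manifold of dimension $d\ge2$, possibly with boundary. For $V\in C^\infty(M)$, put $L=\Delta+\nabla V$ and let $m$ be the probability measure proportional to $\mathrm e^V\mathrm{dvol}$. Throughout we assume
$$\mathrm{Ric}^V:=\mathrm{Ric}-\mathrm{Hess}_V\ge0,\qquad \mathbb I_{\partial M}\ge0, \tag{1.1}$$
where $\mathbb I_{\partial M}$ is the second fundamental form. We write $\|\cdot\|$ for the norm of $L^2(m)$. The letters $c,C$ denote positive numerical constants, which in particular do not depend on $d$.

For a non-empty relatively open set $D\subset M$, let $H^1_0(D)$ be the closure in $H^1(M)$ of the smooth functions whose support lies in $D$. The form $\|\nabla\phi\|^2$ on $H_0^1(D)$ defines a self-adjoint realization $H_D$ of $-L$. For $D=M$ this is the Neumann (or closed) problem, and for $D\cap\partial M=\varnothing$ it is the Dirichlet problem. In every case we number the eigenvalues from zero and set
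$$\lambda_0(D)\le\lambda_1(D)\le\cdots,\qquad N_D(\nu)=\#\{k:\lambda_k(D)\le\nu^2\}.$$

Arnaudon, Thalmaier and Wang [1] showed that under (1.1), with $V=0$, each Dirichlet or Neumann eigenfunction $\phi$ of $M$ with eigenvalue $\lambda>0$ satisfies
$$\sqrt{\lambda/(d\mathrm e)}\;\|\phi\|_\infty\le\|\nabla\phi\|_\infty\le C\sqrt\lambda\,\|\phi\|_\infty .$$
Thus one-sided curvature bounds force an eigenfunction to oscillate like a plane wave of frequency $\sqrt\lambda$. We study the converse problem. Do the same bounds force every frequency to be present in the spectrum, and if so, with what accuracy and multiplicity?

For Euclidean Dirichlet problems and for homogeneous manifolds, gaps are controlled by the inequalities of Payne, Pólya and Weinberger [15] and of Li [13]. These rely on coordinate functions or on symmetry. On a fixed closed manifold, the sharp Weyl law [10] shows that $\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}$ is bounded, but the bound depends on derivatives of the metric.

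Under (1.1) alone, Funano and Shioya [9] proved $\lambda_k\le C_k\lambda_1$ for closed manifolds, with $C_k$ independent of $d$. They asked whether $\lambda_{k+1}\le C\lambda_k$ holds with a numerical constant. Liu [14] improved their bound to $\lambda_k\le Ck^2\lambda_1$. For convex Euclidean domains, Funano [8] bounded $\lambda_{k+1}/\lambda_k$ by a constant depending on $d$. We know of no earlier dimension-free bound on this ratio.

Our main result says that, up to a numerical dilation, every interval of frequencies contains as many eigenvalues as the initial interval of the same length.

**Theorem 1.1.** *Assume (1.1). There is a numerical constant $C$ such that, for every $D$, every $\nu\ge\sqrt{\lambda_1(M)}$ and every $a\ge0$,*
$$N_D(a+C\nu)\ge N_D(a)+N_D(\nu). \tag{1.2}$$
*Consequently,*
$$\sqrt{\lambda_{k+l}(D)}\le\sqrt{\lambda_k(D)}+C\sqrt{\lambda_l(D)},\qquad k\ge0,\ l\ge1. \tag{1.3}$$

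*Proof.* Inequality (1.2) is proved in Section 2. By the min–max principle, $\lambda_l(D)\ge\lambda_1(M)$ for $l\ge1$. Hence (1.3) follows on taking $a=\sqrt{\lambda_k(D)}$ and $\nu=\sqrt{\lambda_l(D)}$. ∎

**Corollary 1.2.** *Assume (1.1) and write $\lambda_k=\lambda_k(D)$. For $k\ge l\ge1$,*
$$\lambda_{k+1}-\lambda_k\le C\sqrt{\lambda_1\lambda_k},\qquad \lambda_{k+1}\le C\lambda_k,\qquad \lambda_k\le C\,(k/l)^2\lambda_l .$$

*Proof.* Square (1.3) with $l=1$ to get the first two bounds. Iterating (1.3) gives $\sqrt{\lambda_{jl}}\le(1+Cj)\sqrt{\lambda_l}$, and we take $j=\lceil k/l\rceil$. ∎

The second inequality answers the question of [9], and the third contains Liu's theorem as the case $l=1$. Some further comments are in order.

- On the cylinder $[0,\pi]\times\epsilon\mathbb T^{d-1}$, any given number of Neumann eigenvalues satisfy $\lambda_k=k^2$ once $\epsilon$ is small. So (1.3) and the first and third bounds of the corollary are optimal up to the constant. Without a curvature condition they all fail, by [6].
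- For a closed manifold with $\mathrm{Ric}\ge0$ and $V=0$, Cheng's bound on $\lambda_1$ [5] turns (1.3) into $\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\le Cd/\mathrm{diam}(M)$ for all $k$. This is the order of accuracy of the sharp Weyl law, and it needs no bound on volume, injectivity radius or upper curvature.
- If $m(D)\le\frac12$, then $2\lambda_0(D)\ge\lambda_1(M)$ by the Poincaré inequality. Hence (1.2) also gives $\sqrt{\lambda_{k+1}(D)}\le\sqrt{\lambda_k(D)}+C\sqrt{\lambda_0(D)}$, however irregular $D$ is.
- We do not treat negative lower curvature bounds or non-convex $\partial M$, and we make no attempt to optimize $C$.

For the Dirichlet problem in $\mathbb R^d$, one can prove (1.2) by multiplying the low eigenfunctions by $\mathrm e^{\mathrm i\mu x_1}$. The next theorem provides a substitute for this function under (1.1).

**Theorem 1.3.** *Assume (1.1). Let $\nu\ge\sqrt{\lambda_1(M)}$, and let $\Phi\in H^1(M)$ be real with $\|\Phi\|=1$ and $\|\nabla\Phi\|\le\nu$. For every $\mu>0$ there is $u\in C^\infty(M;\mathbb C)$, satisfying the Neumann condition, such that*
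$$|u|\le1,\qquad|\nabla u|\le\mu|u|,\qquad\int_M|u|^2\Phi^2\,\mathrm dm\ge c, \tag{1.4}$$
*and*
$$\|\phi\,(L+\mu^2)u\|\le C\mu\big(\nu\|\phi\|+\|\nabla\phi\|\big),\qquad\phi\in H^1(M). \tag{1.5}$$

The proof is given in Section 3. We run the heat semigroup on real exponentials to obtain positive functions $w$ and $w_*$ that behave like $\mathrm e^{\mu x_1}$ and $\mathrm e^{-\mu x_1}$. Then we take
$$u=\mathrm{const}\cdot w^{(1+\mathrm i)/2}\,w_*^{(1-\mathrm i)/2}.$$
The lower bound in (1.4) comes from Wang's log-Harnack inequality [16] and Klartag's needle decomposition [11]; see Subsection 3.1. The upper bound (1.5) comes from the Bochner formula; see Subsection 3.2.

Several ideas here have precedents. Forming a quasimode from a pair of positive solutions, and controlling it by second derivatives, goes back to Evans [7] on the flat torus. The use of $\Gamma_2$ along such pairs is familiar from entropic interpolation [12]. Oscillating functions of the distance were used by Charalambous and Lu [4] to locate the spectrum of non-compact manifolds.

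## 2 Proof of Theorem 1.1

We deduce (1.2) from Theorem 1.3. Write $H=H_D$ and $N=N_D(\nu)$, and assume $N\ge1$. Let $\phi_1,\dots,\phi_N$ be real orthonormal eigenfunctions of $H$ with eigenvalues at most $\nu^2$. Put
$$\Phi=\Big(\frac1N\sum_j\phi_j^2\Big)^{1/2}.$$
Then $\|\Phi\|=1$ and $|\nabla\Phi|^2\le N^{-1}\sum_j|\nabla\phi_j|^2$, so that $\|\nabla\Phi\|\le\nu$.

Fix $\mu\ge\nu$ and let $u$ be given by Theorem 1.3. Multiplication by $u$ preserves $H_0^1(D)$. Since $u$ satisfies the Neumann condition, integration by parts against elements of $H^1_0(D)$ shows that $u\phi_j$ lies in the domain of $H$, with
$$(H-\mu^2)(u\phi_j)=u\,H\phi_j-2\langle\nabla u,\nabla\phi_j\rangle-\phi_j\,(L+\mu^2)u .$$
By (1.4) and (1.5), the right-hand side has norm at most $C_1\mu\nu$, where $C_1$ is numerical.

For $B\ge1$, let $\Pi$ be the spectral projection of $H$ onto $\{\lambda:|\sqrt\lambda-\mu|\le B\nu\}$. Outside this set we have $|\lambda-\mu^2|\ge B\mu\nu$. Therefore $\|(1-\Pi)u\phi_j\|\le C_1/B$. Choose $B$ such that $C_1^2/B^2\le c/2$, with $c$ from (1.4).

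Since $|u|\le1$, the squared Hilbert–Schmidt norm of $\phi\mapsto\Pi(u\phi)$ is at most the rank of $\Pi$. Thus
$$\operatorname{rank}\Pi\ge\sum_j\|\Pi u\phi_j\|^2\ge N\int|u|^2\Phi^2\,\mathrm dm-\frac{cN}2\ge\frac{cN}2 .$$

So every closed interval of length $2B\nu$ in $[0,\infty)$ contains at least $cN/2$ of the numbers $\sqrt{\lambda_k(D)}$. For a suitable numerical $C$, the interval $(a,a+C\nu]$ contains $\lceil2/c\rceil$ disjoint intervals of this kind. This proves (1.2). ∎

## 3 Proof of Theorem 1.3

We begin with two reductions. Let $P_t=\mathrm e^{tL}$ be the Neumann semigroup. As $s\downarrow0$, the Lipschitz functions $|P_s\Phi|/\|P_s\Phi\|$ converge to $|\Phi|$ in $L^2(m)$, and their gradients have norm at most $\nu$. Since $|u|\le1$, we may therefore assume that $\Phi$ is Lipschitz and non-negative.

The theorem is also invariant under constant rescaling of the metric. So we may assume
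$$\mu\nu=\varepsilon, \tag{3.1}$$
where the numerical constant $\varepsilon>0$ will be fixed in Proposition 3.5. We write $\mathfrak n=\Phi^2m$. This is a probability measure, and $\int|\nabla\Phi^2|\,\mathrm dm\le2\nu$.

Under (1.1), for Lipschitz $f>0$ and $t>0$, one has the gradient estimate and the log-Harnack inequality
$$|\nabla P_tf|\le P_t|\nabla f|,\qquad P_t\log f(x)\le\log P_tf(y)+\frac{\operatorname{dist}(x,y)^2}{4t}; \tag{3.2}$$
see [16] and [17, Chapter 3].

Let $\mathscr C$ be the class of positive Lipschitz functions with $|\nabla f|\le\mu f$. It is closed under positive linear combinations and under $f\mapsto1/f$. Set
$$S_t=\mathrm e^{-\mu^2t}P_t,\qquad Rf=\int_0^\infty\mathrm e^{-t}S_tf\,\mathrm dt=(1+\mu^2-L)^{-1}f .$$

**Lemma 3.1.** *Let $f\in\mathscr C$ and $t>0$. Then:*

(a) *$S_tf$ and $Rf$ belong to $\mathscr C$;*

(b) *$S_tf\cdot S_t(1/f)\le1$;*

(c) *if $\operatorname{dist}(y,z)=4\mu t$, then $S_tf(y)\,S_t(1/f)(z)\ge\mathrm e^{-4\mu^2t}$.*

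*Proof.* Part (a) follows from the gradient estimate. By (a),
$$\log P_tf-P_t\log f=\int_0^tP_s|\nabla\log P_{t-s}f|^2\,\mathrm ds\le\mu^2t .$$
Adding the same inequality for $1/f$ gives (b).

For (c), let $x$ be a midpoint of $y$ and $z$. Apply the log-Harnack inequality to $f$ at $(x,y)$ and to $1/f$ at $(x,z)$, and add. This gives $\log P_tf(y)+\log P_t(1/f)(z)\ge-2\mu^2t$, which is (c). ∎

Given a $1$-Lipschitz function $b$, to be chosen in Lemma 3.3, we define
$$f=\mathrm e^{\mu b},\qquad g=\frac1{Rf},$$
$$w=\int_2^3\sin^2(\pi t)\,S_tf\,\mathrm dt,\qquad w_*=\int_1^2\sin^2(\pi t)\,S_tg\,\mathrm dt,\qquad\rho=ww_* .$$
The functions $w,w_*$ are smooth, belong to $\mathscr C$ and satisfy the Neumann condition.

The function $g$ is chosen so that $\rho$ is bounded. Indeed, for $\tau\in[0,2]$, Lemma 3.1(b) gives
$$\frac1{S_\tau g}\ge S_\tau Rf=\int_\tau^\infty\mathrm e^{\tau-t}S_tf\,\mathrm dt\ge\mathrm e^{-5}\int_2^5S_tf\,\mathrm dt .$$
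With $\bar w=\int_2^3S_tf\,\mathrm dt$ and $\bar w_*=\int_1^2S_tg\,\mathrm dt$, it follows that
$$\rho\le\bar w\,\bar w_*\le\mathrm e^5,\qquad S_\sigma w\cdot S_\tau g\le\mathrm e^5\quad\text{for }\sigma,\tau\in[0,2]. \tag{3.3}$$

The next two subsections bound $\int\rho\,\mathrm d\mathfrak n$ from below and the error $(L+\mu^2)u$ from above.

### 3.1 Lower bound estimate

We first record a one-dimensional fact. Its first part is classical; see [3].

**Lemma 3.2.** *Let $p$ be a log-concave probability density on a compact interval, let $a=\max p$, and let $\varphi$ be Lipschitz. With norms taken in $L^2(p)$,*
$$a\sqrt{\operatorname{Var}_p\varphi}\le2\|\varphi'\|,\qquad\operatorname{TV}(\varphi^2p)\le2a\|\varphi\|^2+8\|\varphi\|\,\|\varphi'\| .$$
*Here $\operatorname{TV}$ is the total variation on $\mathbb R$ of the extension by zero.*

*Proof.* Let $p(x_0)=a$ and $A(x)=\int_{-\infty}^xp$. By log-concavity, $A/p$ is non-decreasing and $(1-A)/p$ is non-increasing. Hence $aA\le p$ to the left of $x_0$, and $a(1-A)\le p$ to its right. For Lipschitz $G$, Fubini's theorem then gives
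$$a\int|G-G(x_0)|\,p\le\int|G'|\,p .$$
The first claim follows by taking $G=(\varphi-\varphi(x_0))^2$ and applying Cauchy–Schwarz.

Now take $G=\varphi^2$. For $0<s<a$, the set $\{p>s\}$ is an interval containing $x_0$, with endpoints $x_s^\pm$. Thus
$$\int G\,|\mathrm dp|=\int_0^a\big(G(x_s^-)+G(x_s^+)\big)\,\mathrm ds\le2aG(x_0)+\int|G'|\,p .$$
Therefore $\operatorname{TV}(Gp)\le2aG(x_0)+2\int|G'|p\le2a\int Gp+4\int|G'|p$. ∎

We shall use the following form of Klartag's theorem [11, Theorems 1.2, 1.4 and 1.5]. It applies to the interior of $M$, which is geodesically convex under (1.1) by [2].

> Let $h$ be bounded with $\int h\,\mathrm dm=0$. Then there are a $1$-Lipschitz function $b$ and a disintegration $m=\int m_q\,\mathfrak q(\mathrm dq)$, where $\mathfrak q$ and the $m_q$ are probability measures, with the following properties for $\mathfrak q$-almost every $q$. First, $\int h\,\mathrm dm_q=0$. Second, either $m_q$ is a Dirac mass, or it has a log-concave density $p_q$ with respect to arclength on a minimizing geodesic $\gamma_q$, along which $b$ increases at unit speed.

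The geodesics $\gamma_q$ are called needles.

**Lemma 3.3.** *There are numerical constants $c_1,\delta_0>0$ and a $1$-Lipschitz function $b$ with the following property. Let $0<\delta\le\delta_0/\nu$, and let $v,v_*\ge0$ be continuous functions such that*
$$v(y)\,v_*(z)\ge1\quad\text{whenever}\quad b(z)-b(y)=\operatorname{dist}(y,z)=\delta .$$
*Then, for every Borel set $U\subset M$,*
$$\Big(\int_Uv\,\mathrm d\mathfrak n\int_Uv_*\,\mathrm d\mathfrak n\Big)^{1/2}\ge c_1-2\,\mathfrak n(U^c).$$

*Proof.* Write $\|\cdot\|_q$ for the norm of $L^2(m_q)$, and put $a_q=\max p_q$. For a given Lipschitz function and almost every $q$, the derivative along $\gamma_q$ is bounded almost everywhere by the length of the gradient.

(i) Suppose that $\Phi_0\ge0$ is Lipschitz, with $\|\Phi_0\|=1$, $\|\nabla\Phi_0\|\le\nu$ and $\int\Phi_0\,\mathrm dm\le1-\eta$ for some $\eta>0$. Apply Klartag's theorem to $h=\Phi_0^2-1$, so that $\|\Phi_0\|_q=1$ for almost every $q$.

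The number $1-\int\Phi_0\,\mathrm dm_q$ lies in $[0,1]$ and has $\mathfrak q$-mean at least $\eta$. So it is at least $\eta/2$ on a set of $\mathfrak q$-measure at least $\eta/2$. On this set $\operatorname{Var}_{m_q}\Phi_0\ge\eta/2$, and in particular $m_q$ is not a Dirac mass.

By Markov's inequality, $\|\nabla\Phi_0\|_q\le2\nu/\sqrt\eta$ outside a set of measure $\eta/4$. Lemma 3.2 now gives a set of needles of measure at least $\eta/4$ on which
$$\|\Phi_0\|_q=1,\qquad\|\nabla\Phi_0\|_q\le2\nu/\sqrt\eta,\qquad a_q\le6\nu/\eta .$$

(ii) We claim that, for a suitable choice of $h$, there is a set $\mathcal Q$ of needles with $\mathfrak q(\mathcal Q)\ge2^{-11}$ on which
$$\tfrac12\le\|\Phi\|_q\le\tfrac32,\qquad\|\nabla\Phi\|_q\le C\nu,\qquad a_q\le C\nu. \tag{3.4}$$
If $\int\Phi\,\mathrm dm\le1-2^{-9}$, this is (i) with $\Phi_0=\Phi$.

Otherwise $\|\Phi-1\|^2<2^{-8}$. Take an eigenfunction of $H_M$ with eigenvalue $\lambda_1(M)$. Its positive part or its negative part vanishes outside a set of measure at most $1/2$. Let $\Phi_0$ be that part, normalized. Then $\|\nabla\Phi_0\|^2=\lambda_1(M)\le\nu^2$ and $\int\Phi_0\,\mathrm dm\le2^{-1/2}<3/4$.

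By (i), $a_q\le24\nu$ on a set of needles of measure at least $1/16$. Each of the inequalities $\|\Phi-1\|_q\le1/2$ and $\|\nabla\Phi\|_q\le8\nu$ fails on a set of measure at most $1/64$. This proves the claim.

(iii) Let $b$ be the function associated with this $h$. For $q\in\mathcal Q$, the measure $\mathfrak n_q=\Phi^2m_q$ has density $n_q=(\Phi\circ\gamma_q)^2p_q$. By (3.4) and Lemma 3.2, $\int n_q\ge1/4$ and $\operatorname{TV}(n_q)\le C\nu$.

Put $\omega(x)=\min\{n_q(x),n_q(x+\delta)\}$. If $\delta_0$ is small enough, then
$$\int\omega\ge\tfrac14-\delta\operatorname{TV}(n_q)\ge\tfrac18 .$$
Let $E$ be the set of $x$ such that $\omega(x)>0$ and both $\gamma_q(x)$ and $\gamma_q(x+\delta)$ lie in $U$. The hypothesis on $v,v_*$ applies to these pairs of points. By Cauchy–Schwarz,
$$\tfrac18-2\,\mathfrak n_q(U^c)\le\int_E\omega\le\Big(\int_Uv\,\mathrm d\mathfrak n_q\int_Uv_*\,\mathrm d\mathfrak n_q\Big)^{1/2}.$$
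Integrating over $\mathcal Q$ and applying Cauchy–Schwarz once more gives the result, with $c_1=2^{-14}$. ∎

From now on, $b$ is the function of Lemma 3.3.

**Lemma 3.4.** *For every $f_0\in\mathscr C$ and $\Lambda>0$,*
$$\mathfrak n(Rf_0>\Lambda f_0)\le2/\Lambda+4\varepsilon .$$

*Proof.* Put $F=Rf_0$, $X=\nabla\log F$, $X_0=\nabla\log f_0$ and $\psi=\mu^2-|X|^2\ge0$. Then $F$ satisfies the Neumann condition, and
$$L\log F=\psi+1-f_0/F .$$
Let $\theta=F/(F+\Lambda f_0)$, so that $\nabla\theta=\theta(1-\theta)(X-X_0)$. Since
$$\langle X_0-X,X\rangle\le\tfrac12\big(|X_0|^2-|X|^2\big)\le\psi,$$
we have $-\langle\nabla\theta,X\rangle\le\theta\psi$. Multiply the equation for $\log F$ by $\Phi^2\theta$ and integrate by parts. This gives
$$\int\theta\,(\psi+1-f_0/F)\,\mathrm d\mathfrak n\le\mu\int|\nabla\Phi^2|\,\mathrm dm+\int\theta\psi\,\mathrm d\mathfrak n .$$
As $\theta f_0/F\le1/\Lambda$, we obtain $\int\theta\,\mathrm d\mathfrak n\le1/\Lambda+2\varepsilon$. Finally, $\theta\ge1/2$ on $\{F>\Lambda f_0\}$. ∎

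**Proposition 3.5 (Lower bound estimate).** *If the numerical constant $\varepsilon$ in (3.1) is small enough, then $\int\rho\,\mathrm d\mathfrak n\ge c$.*

*Proof.* Take $\Lambda=32/c_1$ and $\varepsilon\le\min\{c_1/64,\ \delta_0/20\}$. By Lemma 3.4, the set
$$U=\{Rf\le\Lambda f\}\cap\{R(1/f)\le\Lambda/f\}$$
satisfies $\mathfrak n(U^c)\le c_1/4$.

For $0<t\le5$, put $v_t=S_tf/f$ and $v_t^*=f\,S_t(1/f)$. If $b(z)-b(y)=\operatorname{dist}(y,z)=4\mu t$, then $f(z)/f(y)=\mathrm e^{4\mu^2t}$. So Lemma 3.1(c) gives $v_t(y)\,v_t^*(z)\ge1$. Since $4\mu t\le\delta_0/\nu$, Lemma 3.3 yields
$$\Big(\int_Uv_t\,\mathrm d\mathfrak n\int_Uv_t^*\,\mathrm d\mathfrak n\Big)^{1/2}\ge\frac{c_1}2 .$$
On $U$ we have $\int_0^5v_t^*\,\mathrm dt\le\mathrm e^5fR(1/f)\le\mathrm e^5\Lambda$. Integrate the last display over an interval $J\subset[0,5]$ of length $1/2$ and apply Cauchy–Schwarz. The result is
$$\int_J\int_Uv_t\,\mathrm d\mathfrak n\,\mathrm dt\ge\frac{c_1^2}{16\,\mathrm e^5\Lambda}.$$

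Fix $\tau\in[1,2]$ and take $J=[\tau+\frac94,\tau+\frac{11}4]$. Then $S_\tau w\ge\frac12\int_JS_tf\,\mathrm dt$, while $g\ge1/(\Lambda f)$ on $U$. Hence
$$\int g\,S_\tau w\,\mathrm d\mathfrak n\ge c_2:=\frac{c_1^2}{32\,\mathrm e^5\Lambda^2}. \tag{3.5}$$

It remains to move $S_\tau$ from $w$ to $g$. For $0<\sigma<\tau$, put $F_1=S_\sigma w$ and $F_2=S_{\tau-\sigma}g$. Both belong to $\mathscr C$, and $F_1F_2\le\mathrm e^5$ by (3.3). Therefore
$$\Big|\frac{\mathrm d}{\mathrm d\sigma}\int F_1F_2\,\mathrm d\mathfrak n\Big|=\Big|\int\langle\nabla\Phi^2,\,F_2\nabla F_1-F_1\nabla F_2\rangle\,\mathrm dm\Big|\le4\mathrm e^5\varepsilon .$$
We require in addition that $8\mathrm e^5\varepsilon\le c_2/2$; note that $c_2$ does not depend on $\varepsilon$. Then (3.5) gives $\int w\,S_\tau g\,\mathrm d\mathfrak n\ge c_2/2$. Integrating against $\sin^2(\pi\tau)\,\mathrm d\tau$ over $[1,2]$, we obtain $\int\rho\,\mathrm d\mathfrak n\ge c_2/4$. ∎

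### 3.2 Upper bound estimate

In this subsection, integrals without an indicated measure are taken over $M$ with respect to $m$. Put
$$X=\nabla\log w,\qquad Y=\nabla\log w_*,\qquad Z=X+Y=\nabla\log\rho,$$
$$\psi=\mu^2-|X|^2,\qquad\psi_*=\mu^2-|Y|^2,\qquad r=\frac{Lw}w-\mu^2,\qquad r_*=\frac{Lw_*}{w_*}-\mu^2 .$$
Since $w,w_*\in\mathscr C$, we have $\psi,\psi_*\ge0$. The deviation from a pair of exact exponentials is measured by
$$\Theta:=\mu^2+\langle X,Y\rangle=\tfrac12\big(\psi+\psi_*+|Z|^2\big). \tag{3.6}$$
Direct computation gives
$$L\log w=\psi+r,\qquad L\log w_*=\psi_*+r_*,\qquad L\rho=\rho\,(2\Theta+r+r_*). \tag{3.7}$$

Write $f_t=S_tf$, $\beta(t)=\sin\pi t$ for $t\in[2,3]$, and $\hat w=\int_2^3\beta f_t\,\mathrm dt$. By Cauchy–Schwarz, $\hat w\le\sqrt{w\bar w}$. Since $(L-\mu^2)f_t=\partial_tf_t$, we have
$$r\,w=-\int_2^3(\beta^2)'f_t\,\mathrm dt,\qquad|(\beta^2)'|\le2\pi\beta. \tag{3.8}$$
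The same reasoning applies to $w_*$. Together with (3.3), this gives
$$\hat w\,w_*\le C\sqrt\rho,\qquad\sqrt\rho\,\big(1+|r|+|r_*|\big)\le C. \tag{3.9}$$

**Proposition 3.6 (Upper bound estimate).** *For every $\phi\in H^1(M)$,*
$$\|\phi\sqrt\rho\;\Theta\|\le C\big(\|\phi\|+\mu\|\nabla\phi\|\big).$$

*Proof.* By density we may assume that $\phi$ is smooth and real. Set
$$Q=\phi^2\rho,\qquad\mathcal J=\|\phi\sqrt\rho\;\Theta\|,\qquad\mathcal E=\|\phi\|+\mu\|\nabla\phi\| .$$
It suffices to show that $\mathcal J^2\le C\mathcal E(\mathcal E+\mathcal J)$.

For a smooth function $A$ satisfying the Neumann condition, define
$$\mathcal B(A)=-\int\Big(\tfrac12\langle\nabla Q,\nabla|\nabla A|^2\rangle+Q\,\langle\nabla A,\nabla LA\rangle\Big).$$
The inward normal derivative of $|\nabla A|^2$ equals $2\,\mathbb I_{\partial M}(\nabla A,\nabla A)$. Hence the Bochner formula gives
$$\mathcal B(A)=\int Q\,\big(|\mathrm{Hess}_A|^2+\mathrm{Ric}^V(\nabla A,\nabla A)\big)+\int_{\partial M}Q\,\mathbb I_{\partial M}(\nabla A,\nabla A)\,\mathrm dm_\partial,$$
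where $m_\partial$ is the boundary measure induced by $m$. By (1.1), $\mathcal B$ is a non-negative quadratic form which dominates $\int Q\,|\mathrm{Hess}_A|^2$. In particular, if $|\nabla A|\le2\mu$, then (3.3) and Cauchy–Schwarz give
$$\Big|\int\rho\,\langle\nabla\phi^2,\nabla|\nabla A|^2\rangle\Big|\le C\mathcal E\sqrt{\mathcal B(A)}. \tag{3.10}$$

*Step 1.* We claim that
$$\int Q\,|\langle X,\nabla r\rangle|\le C\mathcal E(\mathcal E+\mathcal J). \tag{3.11}$$
Let $X_t=\nabla\log f_t$, $\psi_t=\mu^2-|X_t|^2\ge0$ and
$$\Theta_t=\mu^2+\langle X_t,Y\rangle=\tfrac12\big(\psi_t+\psi_*+|X_t+Y|^2\big).$$
We have $2\langle X,X_t-X\rangle=\psi-\psi_t-|X_t-X|^2$, and
$$|X_t-X|^2\le2|X_t+Y|^2+2|Z|^2\le4(\Theta_t+\Theta).$$
Therefore $|\langle X,X_t-X\rangle|\le3(\Theta+\Theta_t)$.

By (3.8), $w\nabla r=-\int_2^3(\beta^2)'f_t\,(X_t-X)\,\mathrm dt$. It follows that
$$\rho\,|\langle X,\nabla r\rangle|\le6\pi\Big(\hat w\,w_*\Theta+\mu^2\hat w\,w_*+\langle\nabla\hat w,\nabla w_*\rangle\Big).$$
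By (3.9), $\int\phi^2\hat w\,w_*\Theta\le C\mathcal E\mathcal J$. For the other two terms we integrate by parts:
$$\int\phi^2\big(\mu^2\hat w\,w_*+\langle\nabla\hat w,\nabla w_*\rangle\big)=-\int\phi^2w_*\,(L-\mu^2)\hat w-\int w_*\langle\nabla\phi^2,\nabla\hat w\rangle .$$
Here $|(L-\mu^2)\hat w|=|\int_2^3\beta'f_t\,\mathrm dt|\le\pi\bar w$ and $|\nabla\hat w|\le\mu\bar w$. By (3.3), the right-hand side is at most $C\mathcal E^2$. This proves (3.11).

*Step 2.* We claim that
$$\mathcal B(\log\rho)\le C\mathcal E(\mathcal E+\mathcal J). \tag{3.12}$$
Use (3.7) together with $\nabla|X|^2=-\nabla\psi$ and $\nabla Q=\rho\nabla\phi^2+Q(X+Y)$. This gives
$$\mathcal B(\log w)=\frac12\int Q\,\langle Y-X,\nabla\psi\rangle+\frac12\int\rho\,\langle\nabla\phi^2,\nabla\psi\rangle-\int Q\,\langle X,\nabla r\rangle .$$
The vector field $\rho(Y-X)=w\nabla w_*-w_*\nabla w$ is tangent to $\partial M$. Its divergence with respect to $m$ is $\rho(r_*-r)$. Hence the first term equals
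$$-\frac12\int\psi\rho\,\Big(\phi^2(r_*-r)+\langle\nabla\phi^2,Y-X\rangle\Big).$$
Since $0\le\psi\le2\Theta$ and $|Y-X|\le2\mu$, this is at most $C\mathcal E\mathcal J$ by (3.9).

The second and third terms are controlled by (3.10) and (3.11). Thus
$$\mathcal B(\log w)\le C\mathcal E(\mathcal E+\mathcal J)+C\mathcal E\sqrt{\mathcal B(\log w)},$$
and so $\mathcal B(\log w)\le C\mathcal E(\mathcal E+\mathcal J)$.

Steps 1 and 2 use only that $f,g\in\mathscr C$ and $\bar w\bar w_*\le\mathrm e^5$, so the same bound holds for $\log w_*$. As $\mathcal B(\log\rho)\le2\mathcal B(\log w)+2\mathcal B(\log w_*)$, we obtain (3.12).

*Step 3.* We now bound $\mathcal J^2$ by $\mathcal B(\log\rho)$. The usual inequality $(\Delta A)^2\le d\,|\mathrm{Hess}_A|^2$ is not dimension-free, so we use the sign of $\psi$ and $\psi_*$ instead. Put
$$\Xi=L\log\rho+\tfrac12|Z|^2=\big(2\Theta-\tfrac12|Z|^2\big)+r+r_* .$$
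By (3.6),
$$\Theta\le2\Theta-\tfrac12|Z|^2\le2\Theta. \tag{3.13}$$
Since $QZ=\phi^2\nabla\rho$, the definition of $\mathcal B$ and an integration by parts give
$$\begin{aligned}\mathcal B(\log\rho)&=-\int\phi^2\langle\nabla\rho,\nabla\Xi\rangle-\frac12\int\rho\,\langle\nabla\phi^2,\nabla|Z|^2\rangle\\&=\int\phi^2\,\Xi\,L\rho+\int\rho\,\Xi\,\langle\nabla\phi^2,Z\rangle-\frac12\int\rho\,\langle\nabla\phi^2,\nabla|Z|^2\rangle .\end{aligned}$$
We estimate the three terms of the last line in turn.

- By (3.7), (3.9) and (3.13), the first is at least $2\mathcal J^2-C\mathcal E\mathcal J$.
- By (3.9), (3.13) and $|Z|\le2\mu$, the second has modulus at most $C\mathcal E(\mathcal E+\mathcal J)$.
- By (3.10), the third has modulus at most $C\mathcal E\sqrt{\mathcal B(\log\rho)}$.

Combining these with (3.12) gives $\mathcal J^2\le C\mathcal E(\mathcal E+\mathcal J)$, as required. ∎

*Proof of Theorem 1.3.* Let $\zeta=(1+\mathrm i)/2$ and
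$$u=\mathrm e^{-5/2}\,w^{\zeta}\,w_*^{\bar\zeta}.$$
This function is smooth and satisfies the Neumann condition. By (3.3), $|u|^2=\mathrm e^{-5}\rho\le1$. Moreover,
$$\frac{|\nabla u|^2}{|u|^2}=|\zeta X+\bar\zeta Y|^2=\tfrac12\big(|X|^2+|Y|^2\big)\le\mu^2 .$$
Together with Proposition 3.5, this proves (1.4).

Next, $\zeta^2=\mathrm i/2$ and $2\zeta\bar\zeta=1$. So (3.7) gives
$$\begin{aligned}\frac{Lu}u&=\zeta(\psi+r)+\bar\zeta(\psi_*+r_*)+\frac{\mathrm i}2\big(|X|^2-|Y|^2\big)+\langle X,Y\rangle\\&=-\mu^2+\Theta+\tfrac12(\psi+\psi_*)+\zeta r+\bar\zeta r_* .\end{aligned}$$
By (3.6) and (3.9), $|(L+\mu^2)u|\le2\sqrt\rho\,\Theta+C$. Proposition 3.6 and the normalization (3.1) now yield
$$\|\phi\,(L+\mu^2)u\|\le C\big(\|\phi\|+\mu\|\nabla\phi\|\big)=C\mu\big(\varepsilon^{-1}\nu\|\phi\|+\|\nabla\phi\|\big).$$
Since $\varepsilon$ is numerical, this is (1.5). ∎
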